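\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The sharp spectral gap of random Schottky surfaces\\ up to exponentially high frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
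Let $X$ be a Schottky surface whose limit set has dimension $\delta$, and let $X_n$ be a uniformly random degree $n$ cover of $X$. Magee and Naud showed that, with probability tending to one, $X_n$ has no new resonance in a fixed compact subset of $\{\Re(s)>\frac\delta2\}$.

We prove that for every $\eps>0$ there is $\kappa>0$ such that, with probability $1-O(1/n)$, there is no new resonance with $\Re(s)\ge\frac\delta2+\eps$ and $|\Im(s)|\le e^{\kappa n}$. We also prove that new resonances accumulate at every point of the line $\Re(s)=\frac\delta2$. So the value $\frac\delta2$ is optimal, as had been conjectured.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X=\Lambda\backslash\mathbb H$ be a \emph{Schottky surface}: a hyperbolic surface of infinite area, without cusps, whose fundamental group $\Lambda$ is finitely generated and non-abelian. Write $\delta\in(0,1)$ for the Hausdorff dimension of the limit set of $\Lambda$. The resolvent $(\Delta_X-s(1-s))^{-1}$ continues meromorphically to $\C$, and its poles are the \emph{resonances} of $X$. The rightmost one is $\delta$. We refer to \cite{Borthwick} for this theory.

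Let $X_n$ be a uniformly random degree $n$ cover of $X$. A resonance of $X_n$ is \emph{new} if its multiplicity is larger for $X_n$ than for $X$. We write \emph{a.a.s.} for `with probability tending to one as $n\to\infty$'. Magee and Naud \cite[Thm.~1.1]{MN2} proved that for each fixed compact $\mathcal K\subset\{\Re(s)>\frac\delta2\}$, a.a.s.\ $X_n$ has no new resonance in $\mathcal K$. Calder\'on, Magee and Naud \cite{CMN} later derived the same statement from strong convergence of random permutations. To our knowledge it is the best result available up to the line $\Re(s)=\frac\delta2$.

Both papers leave two questions open. One is whether the gap persists at high frequency, that is, for large $|\Im(s)|$. This is the regime of the conjecture of Jakobson and Naud \cite{JN}, which predicts that $\frac\delta2$ is the infimum of those $r$ for which $\{\Re(s)>r\}$ contains finitely many resonances. The other is whether $\frac\delta2$ is the true threshold for random covers. Our main theorem addresses the first question.

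\begin{thm}\label{thm:main}
There is $C=C(\Lambda)>0$ with the following property. Let $0<\eps<\frac12$ and $\kappa=\eps^{C/\eps}$. For every $n$, with probability at least $1-\frac1{\kappa n}$, the cover $X_n$ has no new resonance in
\[
\Big\{\,s\,:\,\Re(s)\ge\tfrac\delta2+\eps,\ \ |\Im(s)|\le e^{\kappa n}\,\Big\}.
\]
\end{thm}

The order $1/n$ cannot be improved in general. If $\Lambda$ has rank two, then $X_n$ has a component of degree one with probability of order $1/n$, and $\delta$ is then a new resonance. Our second theorem answers the second question.

\begin{thm}\label{thm:sharp}
Let $t\in\R$, and let $\eps_n\in(0,\frac\delta2)$ satisfy $\eps_n\frac{\log n}{\log\log n}\to\infty$; for example, $\eps_n$ may be constant. Then a.a.s.\ $X_n$ has a new resonance $s$ with
\[
|\Re(s)-\tfrac\delta2|<\eps_n,\qquad |\Im(s)-t|<2\sqrt{\eps_n}.
\]
\end{thm}

For such $\eps_n$, the number $\kappa$ in Theorem \ref{thm:main} is $n^{-o(1)}$. The two theorems therefore locate the rightmost new resonance.

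\begin{cor}
Fix $a<1$, let $1\le T_n\le\exp(n^a)$, and let $\eps_n$ be as in Theorem \ref{thm:sharp}. A.a.s., the largest real part of a new resonance of $X_n$ with $|\Im(s)|\le T_n$ differs from $\frac\delta2$ by less than $\eps_n$.
\end{cor}

These results have counterparts for graphs. Friedman \cite{Friedman} proved Alon's conjecture that random regular graphs have an almost optimal spectral gap, and Bordenave and Collins \cite{BC} proved Friedman's conjecture on random covers of a fixed graph. Optimality there comes from the Alon--Boppana bound, whose proof uses self-adjointness. Theorem \ref{thm:sharp} plays the role of that bound for resonances of random covers. Neither of our theorems proves the Jakobson--Naud conjecture, which concerns a fixed surface and unbounded frequency.

The first result on resonances of $X_n$ is in \cite{MN1}. It gives the threshold $\frac{3\delta}4$ at bounded frequency, and a gap of non-explicit size at all frequencies. For a fixed surface, the known gaps at high frequency \cite{BD1,BD2,CD,Soares} stop well short of $\frac\delta2$. For covers of closed surfaces, Hide, Macera and Thomas \cite{HMT} obtain a polynomial rate for Laplace eigenvalues, using the method of \cite{CGTV}, and Moy \cite{Moy2} obtains a bounded frequency gap for Pollicott--Ruelle resonances.

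To reach frequency $e^{\kappa n}$ we need words of length proportional to $n$, whereas \cite{MN2} uses words of length $O(\log n)$. We prove square root cancellation in $\sum_w a_w\rho_n^0(\gamma_w)$ for words of linear length and \emph{arbitrary} phases of the $a_w$ (Corollary \ref{cor:sqrt}). As in \cite{MN1}, a second moment then suffices, which we take on the small domains of Guillop\'e, Lin and Zworski \cite{GLZ}.

Rare dense subgraphs must first be discarded. This idea is Friedman's \cite{Friedman}; see also \cite{AM}. We follow Bordenave \cite{Bordenave} in expanding over paths with centered matrix entries. The new step is to discard \emph{monomials} rather than paths, by a rule that ignores edges on long unbranched segments. The cancellation on those edges then survives exactly. A second new step is to control the repeated parts of a path by a permanent, which avoids losing powers of the length.

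For Theorem \ref{thm:sharp} we play a zero-free region against a lower bound for a sum over closed geodesics, as in \cite{JN}. Our lower bound comes from a central limit theorem. Related limit theorems, in which $n\to\infty$ before the length grows, appear in \cite{Maoz,Moy1}. Here the geodesics must be longer than a large multiple of $\log n$.

Throughout, $C$ and $c$ are positive constants that depend only on $\Lambda$, unless stated otherwise, and may change from line to line.

\section{Preliminaries}

\subsection{Boundary coding of Schottky groups}

By \cite{Button}, $\Lambda$ has the following description. Let $d\ge2$, $\mathcal I=\{1,\dots,2d\}$ and $\bar i=i+d\bmod 2d$. There are open discs $D_i$, $i\in\mathcal I$, centered on $\R$ and with disjoint closures, and elements $\gamma_i=\gamma_{\bar i}^{-1}$ that map the exterior of $D_{\bar i}$ onto $D_i$. The group $\Lambda$ is free on $\gamma_1,\dots,\gamma_d$. Put $\D=\bigcup_iD_i$. The limit set $\Lambda_\infty$ is a compact subset of $\D\cap\R$ that meets every $D_i$.

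A \emph{word} is a sequence $w=i_1\cdots i_m$ in $\mathcal I$ with $i_{t+1}\ne\bar i_t$ for all $t$. Its length is $|w|=m$, and $\W_m$ is the set of words of length $m$. We write $\gamma_w=\gamma_{i_1}\cdots\gamma_{i_m}$ and $\bar w=\bar i_m\cdots\bar i_1$, and $u\to v$ if $uv$ is a word. For $m\ge1$ let $\Upsilon_w$ be the diameter of $\gamma_{i_1\cdots i_{m-1}}(D_{i_m})$.

\subsection{Random covering spaces and representations}

Let $[n]=\{1,\dots,n\}$. The cover $X_n$ is $\Lambda\backslash(\mathbb H\times[n])$, where $\gamma_1,\dots,\gamma_d$ act on $[n]$ by independent uniform permutations $\sigma_1,\dots,\sigma_d$. Let $\rho_n$ be the resulting representation on $\ell^2([n])$, and $\rho_n^0$ its restriction to the space $V_n^0$ of functions with sum zero. Put $\chi_n=\operatorname{tr}\rho_n^0$.

Let $S_i$ be the $0$--$1$ matrix of $\rho_n(\gamma_i)$, so that $S_{\bar i}=S_i^{\top}$, and let $J$ be the all-ones matrix. If we extend $\rho^0_n$ by zero on constants, then
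\begin{equation}\label{eq:rho}
\rho_n^0(\gamma_w)=(S_{i_1}-\tfrac1nJ)\cdots(S_{i_m}-\tfrac1nJ)\qquad(m\ge1).
\end{equation}

\subsection{Transfer operator and zeta function}

The transfer operator $\LL_s$ acts on square integrable holomorphic maps $f:\D\to V_n^0$. It and its powers are given by
\begin{equation}\label{eq:L}
\LL_s^mf(z)=\sum_{w\in\W_m,\ w\to j}\gamma_w'(z)^s\,\rho_n^0(\gamma_w)^{-1}f(\gamma_wz),\qquad z\in D_j,
\end{equation}
where $\log\gamma_w'$ is the branch that is real on $D_j\cap\R$. Let $\mathcal P$ be the set of unoriented primitive closed geodesics of $X$, and $\ell(\gamma)$ the length of $\gamma$. We use the following standard facts; see \cite[Thm.~10.1, Ch.~15]{Borthwick} and \cite[\S2, Prop.~4.4]{MN1}.

\begin{prop}\label{prop:zeta}
The $\LL_s$ form an entire family of trace class operators, and $Z_n(s)=\det(1-\LL_s)$ is the quotient of the Selberg zeta function of $X_n$ by that of $X$. A point $s$ with $\Re(s)>0$ is a new resonance if and only if $Z_n(s)=0$, that is, if and only if $1$ is an eigenvalue of $\LL_s$. For $\Re(s)>\delta$,
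\begin{equation}\label{eq:euler}
\log Z_n(s)=-2\sum_{\gamma\in\mathcal P}\sum_{k\ge1}\frac{\chi_n(\gamma^k)}{k}\,\frac{e^{-sk\ell(\gamma)}}{1-e^{-k\ell(\gamma)}}.
\end{equation}
\end{prop}

The operator $\LL_s$ is a sum of $2d$ tensor products of a trace class operator independent of $n$ with a unitary operator of $V_n^0$. Hence, for $s$ in a compact set $\mathcal K$,
\begin{equation}\label{eq:growth}
\log|Z_n(s)|\le\|\LL_s\|_{\mathrm{tr}}\le C(\mathcal K)\,n .
\end{equation}

\subsection{Deterministic a priori bounds}

The next lemma is \cite[Lemmas 3.1--3.5, 3.10]{MN1}, as collected in \cite[\S2.4]{MN2}. Its last bound uses Bowen's theorem that the pressure vanishes at $\delta$.

\begin{lem}\label{lem:ups}
There are $K>1$ and $c_0>0$ such that, for non-empty words $u\to v$ and $w\to j$, for $z\in D_j$ and for $m\ge1$,
\[
\Upsilon_{uv}\le K\Upsilon_u\Upsilon_v,\qquad|\gamma_w'(z)|\le K\Upsilon_w,\qquad\Upsilon_w\le Ke^{-2c_0|w|},\qquad\sum_{w\in\W_m}\Upsilon_w^\delta\le K .
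\]
\end{lem}

Define $\theta(\emptyset)=1$ and $\theta(w)=(K\max(\Upsilon_w,\Upsilon_{\bar w}))^{\delta/2}$. Then
\begin{equation}\label{eq:theta}
\theta(\bar w)=\theta(w),\qquad\theta(uv)\le\theta(u)\theta(v)\ \ (u\to v),\qquad\sum_{w\in\W_m}\theta(w)^2\le C .
\end{equation}
In particular $\theta$ is bounded. Sections \ref{sec:graphs}--\ref{sec:moments} use nothing about $X$ except \eqref{eq:theta}.

For each $\gamma\in\mathcal P$ fix a cyclically reduced word $w(\gamma)$ representing it. This word is not a proper power. The derivative of $\gamma_{w(\gamma)}$ at its attracting fixed point is $e^{-\ell(\gamma)}$, so Lemma \ref{lem:ups} gives
\begin{equation}\label{eq:geod}
e^{-\delta\ell(\gamma)/2}\le\theta(w(\gamma)),\qquad|w(\gamma)|\le C\ell(\gamma).
\end{equation}
Finally, the number of oriented primitive closed geodesics of length at most $x$ is asymptotic to $e^{\delta x}/(\delta x)$, by \cite{Guillope,Lalley}. Therefore, for all large $x$,
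\begin{equation}\label{eq:pgt}
\frac cx\le\sum_{\gamma\in\mathcal P,\ x\le\ell(\gamma)<x+1}e^{-\delta\ell(\gamma)}\le\frac Cx .
\end{equation}

\section{Random permutations and random graphs}\label{sec:graphs}

In Sections \ref{sec:graphs}--\ref{sec:moments}, $p$ is an even integer and $N$ is an integer with $1\le N\le n/4$. We put
\begin{equation}\label{eq:param}
\alpha=\frac{10\log p}{p},\qquad\vartheta(w)=\theta(w)e^{-\alpha|w|},\qquad\eta=\sqrt{N/n},\qquad\mu=\frac\eta N .
\end{equation}
Note that $\eta\mu=1/n$, and that $\vartheta$ is symmetric and submultiplicative, as $\theta$ is.

\subsection{Graphs and paths}

An \emph{arc} is a triple $(x,i,y)\in[n]\times\mathcal I\times[n]$. It has origin $x$, letter $i$, and reverse $(y,\bar i,x)$. An \emph{edge} $f$ is a pair of mutually reverse arcs, and we set $S_f=S_i(x,y)$. A \emph{graph} $H$ is a set of edges; its vertices are their endpoints and $|H|$ is the number of edges. The degree of a vertex is the number of arcs leaving it. A graph is \emph{folded} if no two of its arcs have the same origin and the same letter. The random graph $G^\sigma=\{f:S_f=1\}$ is folded.

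A \emph{path} is a sequence $P=(x_0,i_1,x_1,\dots,i_m,x_m)$ in which $w(P)=i_1\cdots i_m$ is a word. It need not lie in $G^\sigma$. Its \emph{steps} are the arcs $(x_{t-1},i_t,x_t)$, and no step is followed by its reverse. Let $H(P)$ be the set of edges it uses.

Suppose that a set of vertices of $H$, called \emph{nodes}, meets each component and contains every vertex of degree other than two. Then $H$ splits into \emph{threads}: segments, possibly closed, whose ends are nodes and whose interior vertices are not. With $k$ threads and $b$ nodes, $k-b$ is the number of edges minus the number of vertices.

\subsection{Centered products}

The following is a variant of estimates in \cite{Bordenave,BC}, in a form that suits $N$ proportional to $n$.

\begin{lem}\label{lem:cancel}
Let $U$ and $F$ be disjoint sets of edges with $|U|+|F|\le N$ and $U\cup F$ folded. Then
\[
\Big|\E\Big[\prod_{f\in U}S_f\prod_{f\in F}\big(S_f-\tfrac1n\big)\Big]\Big|\le(3\eta)^{|F|}\,(n-N)^{-|U|-|F|}.
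\]
\end{lem}

\begin{proof}
By independence we may assume that all edges come from one permutation. Let $a=|U|$ and $h=|F|$. Any $j$ of the edges are all present with probability $(n-j)!/n!=\frac1{n!}\int_0^\infty y^{n-j}e^{-y}dy$. So the expectation equals
\[
\frac1{n!}\int_0^\infty y^{n-a}\Big(\frac1y-\frac1n\Big)^he^{-y}dy=\frac{(n-a-h)!}{n!}\;\E\Big(1-\frac Yn\Big)^h,
\]
where $Y$ has the Gamma distribution with shape, and mean, $y_0=n+1-a-h$. The first factor is at most $(n-N)^{-a-h}$.

Let $h\ge1$ and $\lambda=\sqrt{h/n}\le\frac12$. Then
\[
\E\, e^{\pm\lambda(Y-y_0)}=\big(e^{\mp\lambda}/(1\mp\lambda)\big)^{y_0}\le e^{\lambda^2n}=e^h .
\]
Since $|x|^h\le(h/e\lambda)^he^{\lambda|x|}$, we get $\E|Y-y_0|^h\le2(hn)^{h/2}$. The $L^h$ norm of $n-Y$ is thus at most $N+2\sqrt{hn}\le3\eta n$.
\end{proof}

\subsection{Knots}

Our substitute for Friedman's tangles is the following.

\begin{defn}
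A \emph{knot} is a connected graph of minimum degree at least two, other than a cycle, whose threads all have at most $p$ edges. Here the nodes are the vertices of degree at least three. A graph is \emph{sparse} if it contains no knot. We let $\G(p,N)$ be the event that $G^\sigma$ contains no knot with at most $N$ edges.
\end{defn}

\begin{lem}\label{lem:knots}
There is $C$ such that if $N\le C^{-p}n$, then $\G(p,N)$ has probability at least $1-C^p/n$.
\end{lem}

\begin{proof}
Consider knots with at most $N$ edges, $k$ threads and $b$ nodes, and put $g=k-b$. From $2k\ge3b$ we get $g\ge1$, $k\le3g$ and $b\le\min(2g,N)$. To specify a knot, choose its nodes and then, for each of $k$ numbered threads, the two ends, the word and the interior vertices. Each knot arises at least $k!\ge(b/e)^k$ times. A graph $U$ with $|U|\le N$ lies in $G^\sigma$ with probability at most $(2/n)^{|U|}$. So the expected number of these knots in $G^\sigma$ is at most
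\[
\binom nb\frac{b^{2k}}{k!}\Big(\sum_{j=1}^p(2d)^jn^{j-1}(2/n)^j\Big)^k\le C_1^{pk}\Big(\frac bn\Big)^g
\]
for a constant $C_1$. The sum over $k$ and $b$ is at most $\sum_{g\ge1}3g\,C_1^{3pg}\,\frac{2g}n\,(N/n)^{g-1}\le C^p/n$.
\end{proof}

\section{Sparse graphs and path decomposition}

\subsection{Weighted paths in a sparse graph}

The next proof combines a peeling argument, familiar from the theory of sparse graphs \cite{NO}, with the splitting used in Haagerup's inequality \cite{Haagerup}. All matrices in it are non-negative, so entrywise inequalities imply inequalities between operator norms on $\ell^2([n])$.

\begin{lem}\label{lem:R}
There are $p_0$ and $C$ with the following property. Let $p\ge p_0$ and $\eta\le p^{-4}/C$. Let $|H|\le N$, and let $U\subset H$ be folded and sparse. Define
\[
R_{H,U}(x,y)=\sum_P\vartheta(w(P))\,\mu^{\#\{\text{steps of $P$ outside $U$}\}},
\]
the sum being over paths in $H$ from $x$ to $y$, including the empty path if $x=y$. Then $\|R_{H,U}\|\le Cp^4$.
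\end{lem}

\begin{proof}
Write $p=2L$. We delete the edges of $U$ in stages, giving some vertices a \emph{parent arc} as we go. Since $U$ is sparse, one of the following moves is possible while edges remain.
\begin{enumerate}
\item Some vertex has degree one. Make its arc its parent arc, and delete that edge.
\item Some component is a cycle. Orient it, take these arcs as parent arcs, and delete it.
\item There is a segment $y_0,\dots,y_{p+1}$ in which $y_1,\dots,y_p$ are distinct and have degree two. Call the edge $y_Ly_{L+1}$ \emph{special}. Give $y_j$ the arc to $y_{j-1}$ if $1\le j\le L$, and the arc to $y_{j+1}$ if $L<j\le p$. Delete the segment.
\end{enumerate}
A vertex receives a parent arc only at the moment it becomes isolated. So it has at most one, and the sets $\{y_1,\dots,y_p\}$ of different special edges are disjoint. A non-special step goes \emph{up} if it is a parent arc, and \emph{down} otherwise. A down step cannot be followed by an up step, which would be its reverse. Hence a path without special steps goes up and then down.

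We claim that a path in $U$ of length at most $L$ has at most one special step. Otherwise, between two consecutive special steps it goes $a$ steps up from a vertex $z$ and then $a'$ steps down to a vertex $z'$, with $a,a'<L$. The $a$-th ancestor of $z$ is then the $a'$-th ancestor of $z'$. For $j<L$, the $j$-th ancestors of $y_L$ and $y_{L+1}$ are $y_{L-j}$ and $y_{L+1+j}$. By disjointness, the two special edges coincide, $z=z'$ and $a=a'$. Then some step is followed by its reverse, which is impossible.

Let $T_m(x,y)$ be the sum of $\vartheta(w(P))$ over paths of length $m$ in $U$ from $x$ to $y$. Let $Q_a(x,y)$ be the sum of $\theta(w(P))$ over paths from $x$ to $y$ that consist of $a$ up steps. Each row of $Q_a$ has at most one non-zero entry, so $Q_a^\top Q_a$ is diagonal. As $U$ is folded, a path is determined by its word and its endpoint. So the diagonal entries are at most $\sum_{\W_a}\theta^2\le C$, and $\|Q_a\|\le C$. Also $T_1$ is symmetric with bounded row sums. For $m\le L$, the claim and \eqref{eq:theta} give
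\[
T_m\le e^{-\alpha m}\Big(\sum_{a_1+a_2=m}Q_{a_1}Q_{a_2}^\top+e^\alpha\sum_{a_1+\dots+a_4=m-1}Q_{a_1}Q_{a_2}^\top T_1Q_{a_3}Q_{a_4}^\top\Big).
\]
Thus $\|T_m\|\le C(m+1)^3e^{-\alpha m}$. Since $e^{-\alpha L}=p^{-5}$, we have $\|T_L\|\le\frac12$ if $p_0$ is large. Using $T_{jL+m}\le T_L^jT_m$, we see that $R_0=\sum_{m\ge0}T_m$ has norm at most $Cp^4$.

Let $V(x,y)$ be the sum of $\mu\theta(i)$ over the arcs $(x,i,y)$ of $H$. This matrix is symmetric with row sums at most $CN\mu=C\eta$. Cutting paths at their steps outside $U$ gives $R_{H,U}\le\sum_{j\ge0}R_0(VR_0)^j$. The hypothesis on $\eta$ makes $\|VR_0\|\le\frac12$.
\end{proof}

\subsection{Truncated products}

Since $S_f\in\{0,1\}$, for $r\ge1$ we have
\begin{equation}\label{eq:cr}
\big(S_f-\tfrac1n\big)^r=b_rS_f+\big(-\tfrac1n\big)^r,\qquad b_r=\big(1-\tfrac1n\big)^r-\big(-\tfrac1n\big)^r\in[0,1],\qquad b_1=1 .
\end{equation}
For a path $P$, let $r(f)$ be its number of steps on the edge $f$, and define
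\begin{equation}\label{eq:trunc}
\widetilde S(P)=\sum_{\substack{U\subset H(P)\\ U\text{ sparse}}}\ \prod_{f\in U}b_{r(f)}S_f\prod_{f\in H(P)\setminus U}\big(-\tfrac1n\big)^{r(f)} .
\end{equation}
Without the restriction to sparse $U$, this would be the expansion of $\prod_f(S_f-\frac1n)^{r(f)}$. If $P$ has length at most $N$, the omitted monomials vanish on $\G(p,N)$. By \eqref{eq:rho} we obtain the following.

\begin{lem}\label{lem:trunc}
On $\G(p,N)$, for $1\le|w|\le N$, the $(x,y)$ entry of $\rho_n^0(\gamma_w)$ is the sum of $\widetilde S(P)$ over all paths $P$ from $x$ to $y$ with word $w$.
\end{lem}

\section{The moment method for paths of linear length}\label{sec:moments}

Fix $q\ge1$; in this section constants may depend on $q$. A \emph{system} is a tuple $\bP=(P_1,\dots,P_q)$ of non-empty paths of total length at most $N$. Put
\[
H(\bP)=\bigcup_jH(P_j),\qquad\omega(\bP)=\E\prod_j\widetilde S(P_j),\qquad\vartheta(\bP)=\prod_j\vartheta(w(P_j)).
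\]
Let $g(\bP)$ be the number of edges of $H(\bP)$ minus its number of vertices. There are at most $q$ components, so $g(\bP)\ge-q$.

\begin{prop}\label{prop:key}
There is $C=C(\Lambda,q)$ such that if $p\ge p_0$ and $N\le C^{-p}n$, then
\[
\sum_{\bP}|\omega(\bP)|\,\vartheta(\bP)\le C^pn^q,\qquad\sum_{\bP:\ g(\bP)\ge1}|\omega(\bP)|\,\vartheta(\bP)\le C^p\,\frac Nn .
\]
\end{prop}

\begin{proof}
Take as nodes of $H=H(\bP)$ the vertices of degree other than two and the endpoints of the $P_j$. A path reaching any other vertex enters along one of its two edges and leaves along the other. So the two arcs leaving such a vertex have different letters, and each $P_j$ is a concatenation of traversals of whole threads. Let there be $k$ threads and $b$ nodes, so that $g=k-b$. Every node that is not an endpoint has degree at least three. Hence $2k\ge3(b-2q)$, and
\begin{equation}\label{eq:kb}
k\le3g+6q,\qquad b\le2k,\qquad 1\le k\le N .
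\end{equation}
Let $\Sigma(k,b)$ be the sum of $|\omega(\bP)|\vartheta(\bP)$ over systems with these values of $k$ and $b$. We will prove that
\begin{equation}\label{eq:goal}
\Sigma(k,b)\le C_1^{pk}\,(b/n)^{k-b}
\end{equation}
for a constant $C_1$. This suffices. The terms with $g\le0$ have $k\le6q$ and total at most $C^pn^q$. Those with $g\ge1$ have $b\le N$ and total at most
\[
\sum_{g\ge1}(3g+6q)\,C_1^{p(3g+6q)}(N/n)^g\le C^pN/n .
\]
By enlarging $C$, we may assume that $\eta\le cp^{-4}$ for any given constant $c$.

\medskip\noindent\emph{Step 1: cancellation.}
Order all steps in time, with those of $P_1$ first, then those of $P_2$, and so on. A thread is \emph{simple} if it is traversed exactly once in total, and \emph{multiple} otherwise. If a simple thread has more than $p$ edges, we call all of them \emph{free} except the first and the last. Let $F$ be the set of free edges.

A subgraph of $H$ of minimum degree at least two that contains a free edge contains its whole thread. So it is not a knot. Consequently, whether a subset of $H$ is sparse does not depend on which free edges it contains. By \eqref{eq:trunc},
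\[
\widetilde S(P_j)=\prod_{f\in F\cap H(P_j)}\big(S_f-\tfrac1n\big)\times\big(\text{the sum \eqref{eq:trunc} formed with the non-free edges of }P_j\big).
\]

A \emph{marking} of $\bP$ is a tuple $(U_1,\dots,U_q)$ of sparse sets $U_j\subset H(P_j)\setminus F$ whose union $U$ is folded. Tuples with $U$ not folded contribute zero to $\omega(\bP)$. For a marking, $U\cup F$ is folded too, because neither end of a free edge is a node. Call a step of $P_j$ \emph{virtual} if its edge lies outside $U_j\cup F$. Lemma \ref{lem:cancel} gives
\[
|\omega(\bP)|\le\sum_{\text{markings}}n^{-\#\{\text{virtual steps}\}}\,(3\eta)^{|F|}\,(n-N)^{-|U|-|F|}.
\]

Call a step a \emph{repeat} if its edge has been used before. Call an edge \emph{defective} if it lies on a multiple thread and carries a virtual step. For $f\in H\setminus F$, let $\nu_f$ be the number of virtual steps on $f$, minus one if $f\notin U$. When $f\notin U$, every step on $f$ is virtual. So in all cases $\nu_f$ is at least the number of virtual repeats on $f$, and $\nu_f\ge1$ if $f$ is defective. Writing $n^{-\nu_f}=\eta^{\nu_f}\mu^{\nu_f}$, we get
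\begin{equation}\label{eq:step1}
|\omega(\bP)|\le\sum_{\text{markings}}(n-N)^{-|H|}\,(3\eta)^{|F|}\,\eta^{\#\{\text{defective edges}\}}\,\mu^{\#\{\text{virtual repeats}\}} .
\end{equation}

\medskip\noindent\emph{Step 2: plans.}
Orient each thread by its first traversal, and number the threads in any of the $k!$ possible ways. The \emph{plan} of a marked and numbered system consists of:
\begin{enumerate}
\item[(a)] the set $B$ of nodes, and the two endpoints of each $P_j$;
\item[(b)] the origin and the terminus of each thread;
\item[(c)] for each thread: its word $u$; its interior vertices; the set of $j$ such that $P_j$ uses it; whether it is simple, and if not, the direction of its second traversal; and, for each non-free edge $f$ on it, the set $\{j:f\in U_j\}$.
\end{enumerate}
The plan determines $H$, $F$, the $U_j$ and the defective edges. Give a thread the weight
\[
(n-N)^{-|u|}\,\vartheta(u)\,(3\eta)^{\#\{\text{its free edges}\}}\qquad\text{or}\qquad(n-N)^{-|u|}\,\vartheta(u)^2\,\eta^{\#\{\text{its defective edges}\}},
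\]
according as it is simple or multiple. Let $\operatorname{wt}(\Pi)$ be the product of these weights over the threads of a plan $\Pi$.

We sum the weight of one thread over the data (c). The interior vertices and the factor $(n-N)^{-|u|}$ together give at most $n^{-1}(1-\eta^2)^{-|u|}\le n^{-1}2^{|u|}$. Simple threads therefore contribute at most
\[
\frac Cn\Big(\sum_{m\le p}(8d)^m+\sum_{m>p}4(4d)^m(3\eta)^{m-2}\Big)\le\frac{C^p}n .
\]
On a multiple thread, exactly one choice of $\{j:f\in U_j\}$ makes $f$ non-defective. By \eqref{eq:theta}, and since $\eta$ is small compared with $\alpha$, multiple threads contribute at most
\[
\frac Cn\sum_{m\ge1}\Big(\frac{1+2^q\eta}{1-\eta^2}\Big)^me^{-2\alpha m}\sum_{u\in\W_m}\theta(u)^2\le\frac{C}{\alpha n}\le\frac{C^p}n .
\]
Thus, with (a) and (b) fixed,
\begin{equation}\label{eq:wt}
\sum_{\text{(c)}}\operatorname{wt}(\Pi)\le(C^p/n)^k .
\end{equation}

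Call the first and second traversals of each thread \emph{early}. Removing them from $P_j$ leaves a sequence of possibly empty subpaths, called \emph{runs}: one before each early traversal and one at the end. Every step of a run is a repeat. Let $\nu$ be the number of virtual steps in second traversals. By \eqref{eq:step1} and the symmetry and submultiplicativity of $\vartheta$,
\begin{equation}\label{eq:plans}
\Sigma(k,b)\le\frac1{k!}\sum_\Pi\operatorname{wt}(\Pi)\,A(\Pi),\qquad A(\Pi)=\sum\mu^\nu\prod_{\text{runs }Q}\vartheta(w(Q))\,\mu^{\#\{\text{virtual steps of }Q\}},
\end{equation}
where the last sum is over the marked and numbered systems with plan $\Pi$.

\medskip\noindent\emph{Step 3: a permanent.}
Fix a plan $\Pi$ that occurs. A \emph{source} is the beginning of some $P_j$ or the end of an early traversal. A \emph{target} is the end of some $P_j$ or the beginning of an early traversal. There are $M\le2k+q$ of each. The plan determines the nodes $x_1,\dots,x_M$ and $y_1,\dots,y_M$ at which they sit. The runs join the sources bijectively to the targets, and the system can be recovered from this bijection and the runs. Let $R=\sum_jR_{H,U_j}$, so that $\|R\|\le Cp^4$ by Lemma \ref{lem:R}. Then the sum defining $A(\Pi)$, with the factor $\mu^\nu$ left out, is at most
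\[
\operatorname{per}=\sum_{\pi}\prod_{a=1}^MR(x_a,y_{\pi(a)}),
\]
where $\pi$ ranges over the permutations of $[M]$.

We bound this permanent by the tensor argument of Marcus and Newman \cite{MaNe}. Let $m_x$ and $m_x'$ be the numbers of sources and of targets at $x$. With $(\mathbf e_x)$ the standard basis of $\ell^2([n])$, put $\xi=\sum_\pi\mathbf e_{x_{\pi(1)}}\otimes\dots\otimes\mathbf e_{x_{\pi(M)}}$, and define $\xi'$ in the same way from the $y_a$. Then $\|\xi\|^2=M!\prod_xm_x!$, similarly for $\xi'$, and $\langle\xi,R^{\otimes M}\xi'\rangle=M!\operatorname{per}$. Hence
\[
\operatorname{per}\le\|R\|^M\prod_{x\in B}\sqrt{m_x!\,m_x'!}\,.
\]

Let $t_x$ and $o_x$ count the threads with terminus $x$ and with origin $x$. Let $\nu_x^+$ count the second traversals that end at $x$ with an edge outside $U$, and put $\nu^+=\sum_x\nu_x^+\le k\le N$. Since $U$ is folded, at most $2d$ second traversals end at $x$ with an edge of $U$. So $m_x\le t_x+\nu_x^++2d+q$. Using $(a_1+a_2+a_3)!\le3^{a_1+a_2+a_3}a_1!\,a_2!\,a_3!$ and $b\le 2k$, we get
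\[
\prod_xm_x!\le C^kN^{\nu^+}\prod_xt_x!\,.
\]
Likewise $\prod_xm_x'!\le C^kN^{\nu^-}\prod_xo_x!$, where $\nu^-$ counts the second traversals that begin with an edge outside $U$. Steps of second traversals on edges outside $U$ are virtual, so $\nu\ge\max(\nu^+,\nu^-)$. As $\mu\le1/N$, this gives $\mu^\nu\le N^{-(\nu^++\nu^-)/2}$. We conclude that
\begin{equation}\label{eq:A}
A(\Pi)\le C^{pk}\prod_{x\in B}\sqrt{o_x!\,t_x!}\,.
\end{equation}

\medskip\noindent\emph{Step 4: summation.}
The right side of \eqref{eq:A} depends only on the data (a) and (b). The list of origins and the list of termini each range over $B^k$. By Cauchy--Schwarz,
\[
\sum_{\text{(b)}}\prod_x\sqrt{o_x!\,t_x!}=\Big(\sum_{B^k}\prod_x\sqrt{o_x!}\Big)^2\le b^k\sum_{B^k}\prod_xo_x!=b^k\,k!\binom{k+b-1}{k}\le8^k\,b^k\,k!\,.
\]
There are at most $\binom nbb^{2q}\le C^k(n/b)^b$ choices for (a). Together with \eqref{eq:wt}, \eqref{eq:plans} and \eqref{eq:A}, this gives $\Sigma(k,b)\le C_1^{pk}(n/b)^bb^kn^{-k}$, which is \eqref{eq:goal}.
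\end{proof}

\begin{cor}\label{cor:sqrt}
There is $C_2=C_2(\Lambda)$ with the following property. Let $p\ge p_0$ be even and $1\le m\le C_2^{-p}n$. The event $\G=\G(p,2m)$ has probability at least $1-C_2^p/n$, and for all complex numbers $a_w$ with $|a_w|\le\theta(w)$,
\[
\E\Big[\mathbf 1_\G\,\Big\|\sum_{w\in\W_m}a_w\rho_n^0(\gamma_w)\Big\|_{\HS}^2\Big]\le C_2^p\,n^2e^{2\alpha m}.
\]
\end{cor}

\begin{proof}
The first claim is Lemma \ref{lem:knots}. By Lemma \ref{lem:trunc}, on $\G$ the squared Hilbert--Schmidt norm equals $\sum_{x,y}|\sum_Pa_{w(P)}\widetilde S(P)|^2$, where $P$ runs over the paths of length $m$ from $x$ to $y$. This expression is non-negative everywhere, so we may drop $\mathbf 1_\G$. Now expand the square, and apply Proposition \ref{prop:key} with $q=2$, $N=2m$ and $|a_w|\le e^{\alpha m}\vartheta(w)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $p$ be the least even integer with $p\ge p_0$ and $\alpha\le c_0\eps/2$. Then $p\le C\eps^{-1}\log(1/\eps)$. By taking the constant in the definition of $\kappa$ large, we make $\kappa$ smaller than any given constant, uniformly in $\eps$, and we ensure that
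\[
\kappa^{1/4}\le\min(C_2^{-p},\,c_0\eps/2).
\]
We may assume $\kappa n\ge1$, as otherwise there is nothing to prove. Then $n$ and $m=\lfloor C_2^{-p}n\rfloor$ are large, and
\begin{equation}\label{eq:m}
c_0\eps m\ge\kappa^{1/2}n\ge\sqrt n .
\end{equation}

Fix $h_0\in(0,1)$ smaller than the distance from $\Lambda_\infty$ to $\partial\D$. Put $h=h_0e^{-\kappa n}$, and let $\Omega\subset\D$ be the open $h$-neighborhood of $\Lambda_\infty$ in $\C$. For $z\in\Omega\cap D_j$ and $\zeta\in\Omega$ define
\[
M_s(z,\zeta)=\sum_{w\in\W_m,\ w\to j}\gamma_w'(z)^s\,\frac{\mathbf 1\{|\zeta-\gamma_wz|<h/2\}}{\pi h^2/4}\,\rho_n^0(\gamma_w)^{-1},\qquad I(s)=\int_\Omega\int_\Omega\|M_s(z,\zeta)\|_{\HS}^2 ,
\]
the integrals being with respect to area.

We claim that $I(s)\ge1$ if $s$ is a new resonance with $\Re(s)>0$. By Proposition \ref{prop:zeta} there is $f\ne0$ with $\LL_s^mf=f$. It does not vanish identically on $\Omega$, because $\Omega$ meets every $D_j$. For $w$ and $z$ as above, $|\gamma_w'|\le\frac12$ on $D_j$, since $m$ is large. As $\gamma_w$ preserves $\Lambda_\infty$, the disc of radius $h/2$ about $\gamma_wz$ lies in $\Omega$. By \eqref{eq:L} and the mean value property, $f(z)=\int_\Omega M_s(z,\zeta)f(\zeta)$ for $z\in\Omega$. Cauchy--Schwarz now proves the claim.

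Next we bound $I$ on the rectangle
\[
\mathcal R=\{\,s\,:\,\tfrac\delta2+\tfrac\eps2\le\Re(s)\le2,\ |\Im(s)|\le2e^{\kappa n}\,\}.
\]
For $w\to j$, the derivative $\gamma_w'(z)$ is a positive multiple of $(z-x_w)^{-2}$, where $x_w=\gamma_w^{-1}(\infty)$ is real and lies in the closure of a disc other than $D_j$. Hence $|\arg\gamma_w'(z)|\le C|\Im z|\le Ch$ on $\Omega\cap D_j$. By Lemma \ref{lem:ups}, for $s\in\mathcal R$,
\[
|\gamma_w'(z)^s|\le C|\gamma_w'(z)|^{\Re(s)}\le C\,\theta(w)\,e^{-c_0\eps m}.
\]
The matrix $\rho_n^0(\gamma_w)^{-1}$ is the transpose of $\rho_n^0(\gamma_w)$, and transposition preserves the Hilbert--Schmidt norm. So Corollary \ref{cor:sqrt} applies for each fixed $s,z,\zeta$, with one and the same event $\G$. It gives
\[
\E[\mathbf 1_\G\, I(s)]\le Ch^{-4}e^{-2c_0\eps m}\,C_2^p\,n^2e^{2\alpha m}\le C\,C_2^p\,n^2e^{4\kappa n-c_0\eps m}\qquad(s\in\mathcal R).
\]

The function $I$ is subharmonic, since $M_s(z,\zeta)$ is entire in $s$. Suppose there is a new resonance in the region of the theorem. Its real part is at most $\delta$, so the disc of radius $\eps/2$ about it lies in $\mathcal R$, and therefore $\int_{\mathcal R}I\ge\pi\eps^2/4$. By Markov's inequality and \eqref{eq:m}, the probability that this happens and $\G$ holds is at most
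\[
C\eps^{-2}C_2^p\,n^2e^{5\kappa n-c_0\eps m}\le n^3e^{-\sqrt n/2}\le\frac1n .
\]
Finally, $\G$ fails with probability at most $C_2^p/n\le\kappa^{-1/4}/n$. The sum of these two probabilities is less than $1/(\kappa n)$. \qed

\section{Proof of Theorem \ref{thm:sharp}}

\subsection{Fixed points of long words}

\begin{prop}\label{prop:clt}
Let $\ell_n=o\big((\log n)^2/\log\log n\big)$. For each $n$, let $(a_\gamma)_{\gamma\in\mathcal P}$ be real numbers that vanish for $\ell(\gamma)>\ell_n$ and satisfy $|a_\gamma|\le Ce^{-\delta\ell(\gamma)/2}$. Put $\varsigma^2=\sum_\gamma a_\gamma^2$, and assume that $\varsigma\ge n^{-o(1)}$ and $\max_\gamma|a_\gamma|=o(\varsigma)$. Then $\varsigma^{-1}\sum_\gamma a_\gamma\chi_n(\gamma)$ converges in law to a standard Gaussian.
\end{prop}

\begin{proof}
By \eqref{eq:geod}, the words $w(\gamma)$ involved have length at most an integer $N_0=\beta_n(\log n)^2/\log\log n$, where $\beta_n\to0$. We may assume $\beta_n\ge1/\log n$. Take $p=2\lceil\sqrt{\beta_n}\log n\rceil$. Then $p\to\infty$, $p=o(\log n)$ and $\alpha N_0=o(\log n)$. In particular $\G(p,N_0)$ holds a.a.s., and $|a_\gamma|\le n^{o(1)}\vartheta(w(\gamma))$. By Lemma \ref{lem:trunc}, on this event our sum equals
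\[
\widetilde Y=\sum_\gamma a_\gamma\sum_{P\text{ closed},\ w(P)=w(\gamma)}\widetilde S(P).
\]
It suffices to show that each moment of $\widetilde Y/\varsigma$ tends to the Gaussian one. Fix $q$, put $N=qN_0$, and expand $\E\widetilde Y^q$ as a sum over systems $\bP$ of closed paths. By Proposition \ref{prop:key}, those with $g(\bP)\ge1$ contribute at most $n^{-1+o(1)}=o(\varsigma^q)$.

The words are cyclically reduced, so $H=H(\bP)$ has minimum degree at least two. In the remaining systems $H$ is therefore a disjoint union of cycles, and it is folded and sparse. Each $P_j$ goes exactly once around a cycle, because its word is not a proper power. Two paths on the same cycle represent the same $\gamma\in\mathcal P$, so they have the same word. They are then equal, because this word is neither a proper power nor conjugate to its inverse. Thus these systems correspond bijectively to the following data: a partition of $[q]$; a geodesic $\gamma_A$ for each block $A$; and one of the $n^{|H|}(1+O(N^2/n))$ choices of distinct vertices for the cycles, where $|H|=\sum_A|w(\gamma_A)|$.

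No monomial is omitted in \eqref{eq:trunc}, so $\omega(\bP)=\E\prod_f(S_f-\frac1n)^{r_f}$, where $r_f$ is the size of the block of $f$. Let $F$ be the set of edges with $r_f=1$, and expand the other factors by \eqref{eq:cr}. Lemma \ref{lem:cancel} gives, for large $n$,
\[
|\omega(\bP)|\le(3\eta)^{|F|}(n-N)^{-|F|}\big((n-N)^{-1}+n^{-2}\big)^{|H|-|F|}\le2(3\eta)^{|F|}n^{-|H|}.
\]
If $F$ is empty, the monomial containing every $S_f$ dominates, and $\omega(\bP)=n^{-|H|}(1+O(N^2/n))$.

A block of size one therefore contributes a factor at most $\sum_\gamma|a_\gamma|(3\eta)^{|w(\gamma)|}=O(\eta)=o(\varsigma)$. A block of size $j\ge2$ contributes a factor at most $\sum_\gamma|a_\gamma|^j$, which is $\varsigma^2$ for $j=2$ and $o(\varsigma^j)$ for $j\ge3$. So each partition into pairs contributes $(1+o(1))\varsigma^q$, and every other partition contributes $o(\varsigma^q)$. These are the Gaussian moments.
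\end{proof}

For proper powers a crude bound will do. The argument is that of Broder and Shamir \cite{BS}.

\begin{lem}\label{lem:powers}
If $\gamma\in\mathcal P$ and $r=k|w(\gamma)|\le n^{1/4}$, then $\E|\chi_n(\gamma^k)|\le Ck$.
\end{lem}

\begin{proof}
The number $\chi_n(\gamma^k)+1$ counts the closed paths in $G^\sigma$ with word $w(\gamma)^k$. Follow this word from a given vertex, exposing edges as they are needed. A newly exposed edge leads to a vertex already visited with conditional probability at most $r/(n-r)$. So the expected number of starting points for which this happens at least twice is at most $nr^4/(n-r)^2\le C$. If it happens only once and the path is closed, the path traces a cycle with word $w(\gamma)^j$, where $j$ divides $k$. For each $j$, the expected number of such paths is at most $(n/(n-r))^r\le C$.
\end{proof}

\subsection{A Taylor coefficient of the zeta function}

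In this subsection constants may depend on $t$. Write $\eps=\eps_n$, and put
\[
s_0=\tfrac\delta2+1+it,\qquad m=\lceil4\eps^{-1}\log n\rceil .
\]
Then $m\ge8\log n$ and $m=o((\log n)^2/\log\log n)$. By \eqref{eq:euler}, the $m$-th Taylor coefficient of $\log Z_n$ at $s_0$ is $\pm2\tau$, where
\[
\tau=\sum_{\gamma\in\mathcal P}\sum_{k\ge1}\frac{\chi_n(\gamma^k)}k\,\psi(k\ell(\gamma)),\qquad\psi(x)=\frac{x^me^{-s_0x}}{m!\,(1-e^{-x})}.
\]

Suppose that $Z_n$ has no zero in the disc $|s-s_0|<1+\eps$. Then $\log Z_n$ is holomorphic there. Its real part is at most $Cn$ by \eqref{eq:growth}, and $|\log Z_n(s_0)|\le Cn$ by \eqref{eq:euler}. The Borel--Carath\'eodory inequality for Taylor coefficients gives
\begin{equation}\label{eq:small}
|\tau|\le Cn(1+\eps)^{-m}\le C/n .
\end{equation}
We now show that a.a.s.\ $|\tau|>1/m$, which is incompatible with \eqref{eq:small} for large $n$.

Let $\pi_m(x)=x^me^{-x}/m!$. This is a unimodal probability density on $(0,\infty)$, bounded by one. For $x$ at least the length of the shortest closed geodesic, $|\psi(x)|$ lies between $e^{-\delta x/2}\pi_m(x)$ and $Ce^{-\delta x/2}\pi_m(x)$. From $\pi_m((1+\beta)x)\le1$ we get
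\begin{equation}\label{eq:pi}
\pi_m(x)\le(1+\beta)^{-m}e^{\beta x}\qquad(\beta>-1).
\end{equation}
We split $\tau$ into three parts.

\medskip\noindent\emph{Terms with $k\ell(\gamma)>10m$.}
For $x>10m$, \eqref{eq:pi} with $\beta=-\frac34$ gives $|\psi(x)|\le Ce^{-m}e^{-(1+\delta)x/2}$. Since $\frac{1+\delta}2>\delta$ and $|\chi_n|\le n$, these terms total at most $Cne^{-m}\le C/n$.

\medskip\noindent\emph{Terms with $k\ge2$ and $k\ell(\gamma)\le10m$.}
By \eqref{eq:geod} and Lemma \ref{lem:powers}, the expected modulus of their sum is at most
\[
C\sum_{k\ge2}\sum_{\gamma}e^{-\delta k\ell(\gamma)/2}\,\pi_m(k\ell(\gamma)).
\]
By \eqref{eq:pi} with $\beta=\delta/12$, the part with $k\ge3$ is at most $C(1+\delta/12)^{-m}$. By \eqref{eq:pgt}, the part with $k=2$ is
\[
\frac Cm\sum_\gamma\ell(\gamma)e^{-\delta\ell(\gamma)}\pi_{m-1}(2\ell(\gamma))\le\frac Cm\sum_{j\ge0}\ \max_{j\le x\le j+1}\pi_{m-1}(2x)\le\frac Cm .
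\]

\medskip\noindent\emph{Terms with $k=1$ and $\ell(\gamma)\le10m$.}
By Stirling's formula, $\pi_m\ge cm^{-1/2}$ on $[m,m+\sqrt m]$. So \eqref{eq:pgt} gives
\[
\sum_{\ell(\gamma)\le10m}|\psi(\ell(\gamma))|^2\ge cm^{-3/2}.
\]
For $\ell(\gamma)\le10m$, let $a_\gamma$ be the real part of $\psi(\ell(\gamma))$ for all $\gamma$, or the imaginary part for all $\gamma$, whichever gives the larger sum of squares. Then $\varsigma\ge cm^{-3/4}$. Also $\max|a_\gamma|\le C(1+\delta/2)^{-m}$, by \eqref{eq:pi} with $\beta=\delta/2$. Hence Proposition \ref{prop:clt} applies.

\medskip
The first two parts are $o(\varsigma)$ in probability, and $\chi_n$ is real. So the corresponding real or imaginary part of $\tau/\varsigma$ converges in law to a standard Gaussian. As $1/m=o(\varsigma)$, a.a.s.\ $|\tau|>1/m$.

It follows that a.a.s.\ $Z_n$ has a zero $s=\frac\delta2+it+x+iy$ with
\[
(1-x)^2+y^2<(1+\eps)^2 .
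\]
Then $x>-\eps$, so $\Re(s)>0$, and $s$ is a new resonance by Proposition \ref{prop:zeta}. Since $\eps^{-1}\log(1/\eps)=o(\log n)$, Theorem \ref{thm:main} applies with $\kappa=n^{-o(1)}$ and shows that a.a.s.\ $x<\eps$. Therefore $y^2<(1+\eps)^2-(1-\eps)^2=4\eps$. \qed

\end{document}
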